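# The Tian–Yau problem for normal crossing divisors with ample components

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a simple normal crossing anticanonical divisor with $k$ ample components in a Fano manifold $M$ of dimension $n$. We prove that $M\setminus D$ carries a complete Calabi–Yau metric whenever $k\ne n$. In the range $k<n$ this was known for $k=1$ (Tian–Yau) and for two proportional components (Collins–Li). The Kähler potential grows at the rate predicted by the generalized Calabi ansatz. When $k=n$, we show that no metric with this growth exists. The construction uses no gluing. It rests on a Brunn–Minkowski monotonicity formula for the sublevel sets of the potential.

## 1. Introduction

Let $M$ be a Fano manifold of dimension $n\ge2$, and let $D=D_1+\dots+D_k$ be a simple normal crossing anticanonical divisor. Then $X=M\setminus D$ has a holomorphic volume form $\Omega$ with simple poles along $D$. Let $\mu$ be a positive constant multiple of $i^{n^2}\Omega\wedge\bar\Omega$. The *Tian–Yau problem* asks when $X$ carries a complete Kähler metric with $\omega^n=\mu$.

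### Previous results

Tian and Yau [TY] solved the case $k=1$. Collins and Li [CL] solved the case where $k=2$, $n\ge3$, and $D_1,D_2$ are proportional. They also proposed an inductive gluing construction for $k<n$ ample components. When $D_i\equiv d_iL$, its model at infinity is a homogeneous convex function $v$ on $\mathbb R^k_+=[0,\infty)^k$ satisfying
$$
(\partial_{\mathbf d}v)^{n-k}\det D^2v=\text{const},\qquad \partial_{\mathbf d}v=0\ \text{ on }\partial\mathbb R^k_+,\qquad \mathbf d=(d_1,\dots,d_k).\tag{1.1}
$$

Collins, Tong and Yau [CTY] solved (1.1). The real theory was developed further by Collins–Tong [CT] and Collins–Firester–Tong [CFT], and its non-archimedean counterpart by Wang [Wa]. Gluing requires in addition an expansion of $v$ along every face of the orthant [CTY, §2], and it has not been carried out. To my knowledge, existence was open for all $3\le k<n$, and for two non-proportional ample components.

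### New results

From now on every $D_i$ is ample. Choose defining sections $S_i$ and Hermitian metrics such that $x_i=-\log|S_i|^2$ is positive and $\omega_i=dd^cx_i$ extends to a Kähler form on $M$. Here $dd^c=\frac i{2\pi}\partial\bar\partial$. Put
$$
\operatorname{Log}=(x_1,\dots,x_k):X\to\mathbb R^k_+,\qquad \rho=x_1+\dots+x_k,\qquad \alpha=1+\frac{\min(k,n)}n .
$$

**Theorem A.** *The following are equivalent.*

1. *$k\neq n$.*
2. *There is a smooth function $\varphi$ on $X$ such that $\omega=dd^c\varphi$ is a complete Kähler metric, $\omega^n=\mu$, and*
$$C^{-1}\rho^\alpha-C\le\varphi\le C(1+\rho^\alpha).$$

*For $k<n$, the ball of radius $r\ge1$ about a fixed point has volume comparable to $r^{2nk/(n+k)}$.*

The pairs with $k\ge n$ are listed by the classification of ample vector bundles of rank at least $n$ with determinant $-K_M$ [YZ, Pe, Fu], applied to $\bigoplus\mathcal O(D_i)$:

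- If $k>n$, then $D$ consists of $n+1$ hyperplanes in $\mathbb P^n$. The flat metric on $(\mathbb C^*)^n$ satisfies (2).
- If $k=n$, then $D$ consists of a quadric and $n-1$ hyperplanes in $\mathbb P^n$, or of $n$ hyperplane sections of a smooth quadric.

**Corollary.** *Apart from the two families with $k=n$, the complement of every simple normal crossing anticanonical divisor in a Fano manifold of Picard number one carries a complete Calabi–Yau metric.*

The next theorem confirms the prediction of [CL] at the level of potentials.

**Theorem B.** *Let $k<n$ and let $\varphi$ be as in Theorem A. Every sequence $R\to\infty$ has a subsequence along which*
$$R^{-k}\int_{\rho\le BR}\big|R^{-\alpha}\varphi-v(\operatorname{Log}/R)\big|\,d\mu\to0\quad\text{for every }B,$$
*where $v$ is convex, homogeneous of degree $\alpha$, and positive away from $0$.*

*If $D_i\equiv d_iL$, the convergence is uniform on $\{\rho\le BR\}$, and $v$ solves (1.1) in the following weak sense. For a constant $c>0$ and all Borel sets $E\subset\mathbb R^k_+$,*
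$$\int_{\partial v(E)}(p\cdot\mathbf d)_+^{n-k}\,dp=c|E|,$$
*where $\partial v$ is the subdifferential relative to $\mathbb R^k_+$.*

We do not treat non-ample components, uniqueness, or the asymptotics of the metric tensor. For $k=n$ we exclude only metrics with the stated growth.

### Method

We obtain $\omega$ as a limit of rescaled Cheng–Yau metrics on large domains in $X$. A gradient estimate reduces both regularity and completeness of the limit to a two-sided bound on the potential. This bound is easy at the scale of the domain. We carry it down to unit scale in three steps.

- A degree argument selects a domain whose potential has its minimum in the right place (§3).
- The ratio $\mu\{\varphi<h\}/h^{nk/(n+k)}$ is almost nonincreasing in $h$, with summable errors (§4).
- A lower bound on this ratio forces $\{\varphi<h\}$ to be comparable to $\{\rho<h^{1/\alpha}\}$ (§5).

The idea of deducing roundness of sublevel sets from a monotone density comes from the work of Collins and Tong on optimal transport [CT]. Our monotonicity is a level-set relative of the dimensional Brascamp–Lieb inequality [BGG]. The use of uniform Skoda and Kołodziej estimates follows Y. Li [YL].

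For $k=1$, Li, Liu and Viaclovsky [LLV] showed by gluing that the known Tian–Yau metric bubbles off from Cheng–Yau metrics. J. Liu [Liu] uses a different iteration over scales to construct metrics of Euclidean volume growth.

## 2. Preliminaries

In §§2–7 we assume $k<n$ and put
$$m=n-k,\qquad N=k/\alpha,\qquad\text{so that}\quad \frac1N=\frac1k+\frac1n .$$
By the Lefschetz theorem, $Y=D_1\cap\dots\cap D_k$ is connected of dimension $m$. On $\mathbb R^k$ we use the norm $|x|=\sum|x_i|$. We write $\langle f\rangle_Q$ for the mean of $f$ over $Q$. Unless stated otherwise, constants $c,C>0$ depend only on $(M,D)$ and fixed auxiliary choices.

Let $\omega_0=\sum\omega_i$. Fix $\delta>0$ with $\omega_i\ge2\delta\omega_0$ for all $i$; in particular $k\delta\le\frac12$. Define
$$p_i(x)=x_i-\delta\sum_jx_j,\qquad \xi_i=\int_Y\omega_i\wedge\omega_0^{m-1}>0 .$$
Then $dd^cp_i(\operatorname{Log})\ge\delta\omega_0$ and $p_i(\xi)>0$.

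### Reference forms

Let $\tau_i=dx_i\wedge d^cx_i$. We have $\tau_i^2=0$, $\tau_i\le Ce^{x_i}\omega_0$, and $\mu\asymp e^\rho\omega_0^n$. For $r\ge1$ define the Kähler form
$$\beta_r=dd^c\Big(\rho+\frac1{2r}\sum x_i^2\Big)=\sum\Big(1+\frac{x_i}r\Big)\omega_i+\frac1r\sum\tau_i .$$
Take a chart $(z,z')$ in which the components of $D$ are the hyperplanes $z_i=0$, and write $z_i=e^{-w_i}$. Since $\partial x_i-dw_i$ is smooth,
$$\beta_r\ge\omega_0+r^{-1}\sum\tau_i\ge c\,(r^{-1}|dw|^2+|dz'|^2).\tag{2.1}$$
This inequality and the expansion of $\beta_r^n$ give
$$\beta_r^n\ge cr^{-k}\mu,\qquad\int_{\rho\le Br}\beta_r^n\le C_B,\qquad \beta_r^n\le C_Br^{-k}\mu\ \text{ where all }x_i\in[r/B,Br].\tag{2.2}$$
Also $\pm dd^c\chi(\operatorname{Log}/r)\le C\|\chi\|_{C^2}\,\beta_r/r$ for smooth $\chi$ on $\mathbb R^k$.

Let $J\subset\{1,\dots,k\}$, let $D_J=\bigcap_{i\in J}D_i$, and let $\gamma$ be a smooth form on $M$ of bidegree $(n-|J|,n-|J|)$. Polar coordinates show that, weakly as $R\to\infty$,
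$$(\operatorname{Log}/R)_*\Big(R^{-|J|}\gamma\wedge\bigwedge_{i\in J}\tau_i\Big)\to\Big(\int_{D_J}\gamma\Big)dx_J,\tag{2.3}$$
where $dx_J$ is Lebesgue measure on the face $\mathbb R^J_+$.

### Averages

Choose finitely many charts $\{|z_i|\le2,\ |z'|\le2\}$, indexed by $a$, with $D_i=\{z_i=0\}$ for all $i$. Choose smooth functions $\chi_a\ge0$ supported in $\{|z_i|<1,|z'|<1\}$ with $\sum\chi_a=1$ near $Y$. In chart $a$ write $w=x/2+i\vartheta$ and
$$\chi_a\mu=f_a(z,z')\,dx\,d\vartheta\,dV(z'),$$
where $f_a$ is smooth.

Let $\mathcal T$ be the disjoint union over $a$ of the sets $(S^1)^k\times\{|z'|\le1\}$, with the measures $f_a(0,z')\,d\vartheta\,dV(z')$. Scale $\mu$ so that this is a probability measure $d\mathsf t$. The charts define a map $q:\mathbb R^k_+\times\mathcal T\to X$ with $\operatorname{Log}q(x,\mathsf t)=x+O(1)$. For a function $F$ on $X$ put
$$\overline F(x)=\int_{\mathcal T}F(q(x,\mathsf t))\,d\mathsf t .$$

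If $F\ge0$, then $\int\overline F\,dx\le C\int F\,d\mu$. If $F$ is supported in $\{\rho\le r\}$ with $r\geq1$, then
$$\Big|\int_XF\,d\mu-\int_{\mathbb R^k_+}\overline F\,dx\Big|\le Cr^{k-1}\sup|F| .\tag{2.4}$$
Indeed, at most $k-1$ components meet at any point outside $Y$, and $f_a(z,z')-f_a(0,z')=O(\sum e^{-x_i/2})$.

Derivatives in $\vartheta$ average to zero. Hence $\nabla\overline F$ and $D^2\overline F$ are the averages of $(F_{w_i})$ and $(F_{w_i\bar w_j})$. In particular $\overline F$ is convex if $F$ is plurisubharmonic (psh).

For $F$ smooth and strictly psh, and for $v$ smooth with $D^2v>0$, put
$$A_F=\operatorname{tr}_{dd^cF}(dF\wedge d^cF),\qquad A_v=(D^2v)^{-1}(\nabla v,\nabla v).$$
These are the least numbers with $dF\wedge d^cF\le A_F\,dd^cF$ and $\nabla v\otimes\nabla v\le A_vD^2v$. By Cauchy–Schwarz,
$$A_{\overline F}\le\overline{A_F}.\tag{2.5}$$

### Pointwise bounds from averages

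**Lemma 2.1.** *Let $r$ be large and $q\in X$. Let $F$ be smooth and strictly psh near $\operatorname{Log}^{-1}(\operatorname{Log}q+[0,4r]^k)$. Put $Q=\operatorname{Log}q+[\delta r/4,3r]^k$. Then for every real $s$,*
$$F(q)-s\le C\,\big\langle\,\overline{(F-s)_+}\,\big\rangle_Q .$$

*Proof.* Let $g_i=p_i(\operatorname{Log}-\operatorname{Log}q)$ and
$$Z=\{g_1,\dots,g_k\ge0,\ \rho\le\rho(q)+r\}.$$
Summing the $g_i$ shows that $\rho\ge\rho(q)$ on $Z$. Hence $\operatorname{Log}Z\subset\operatorname{Log}q+[0,r]^k$. Let $q'$ maximize $F$ on the compact set $Z$, which contains $q$.

We claim that $\rho(q')=\rho(q)+r$. Put $g_0=F$. In coordinates centered at $q'$, each $g_i-g_i(q')$ has the form $\operatorname{Re}P_i+H_i+o(|z|^2)$. Here $P_i$ is holomorphic, $P_i(0)=0$, and $H_i$ is positive definite. Since $k<n$, the set $\{P_1=\dots=P_k=0\}$ contains a curve through $q'$. On this curve there are points $z\neq0$ arbitrarily close to $0$ with $\operatorname{Re}P_0(z)\ge0$. All of $g_0,\dots,g_k$ are larger at such points than at $q'$. This proves the claim.

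It follows that $\operatorname{Log}q'\in\operatorname{Log}q+[\delta r,r]^k$, so $q'$ is close to $Y$. Choose a chart with $\chi_a(q')\ge c$. Apply the sub-mean value inequality to $(F-s)_+$ on a ball of fixed radius in the coordinates $(w,z')$. This bounds $F(q')-s$ by $C$ times the supremum of $\overline{(F-s)_+}$ over $\operatorname{Log}q+[\delta r/2,2r]^k$. A nonnegative convex function on $Q$ is bounded on this smaller cube by $C$ times its mean over $Q$. ∎

**Lemma 2.2.** *Let $F,F_0$ be continuous psh functions on an open set $U\subset X$, and let $R$ be large. Suppose that $E=\{F<F_0\}$ is relatively compact in $U$, that $E\subset\{\rho\le BR\}$, and that $(dd^cF)^n\le B\mu$ on $E$. Then*
$$F\ge F_0-C_BR^\alpha\big(R^{-k}\mu(E)\big)^{1/2n}.$$

*Proof.* We use Kołodziej's theorem [Ko] in the form of [DGG, Theorem 1.1]. Let $\omega'$ be a Kähler form on $M$. Let $\nu$ be a probability measure with $\int e^{-c\psi}d\nu\le C$ for all $\omega'$-psh $\psi$ with $\sup\psi=0$. Let $f\nu$ be a probability measure with $\|f\|_{L^2(\nu)}\le2$. Then the solution of
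$$(\omega'+dd^c\psi)^n=\Big(\int\omega'^n\Big)f\nu,\qquad\sup\psi=0,$$
is bounded in terms of $n,c,C$ only.

After replacing $R$ by $BR$ we may assume $E\subset\{\rho\le R\}$. We may also assume $E\ne\emptyset$. Take $\omega'=\omega_0/R$, and let $\nu$ be the normalized restriction of $\mu$ to $\{\rho\le R\}$. Then $\nu\le Ce^R\omega_0^n$. Jensen's inequality and the uniform Skoda estimate for $\omega_0$ give
$$\int e^{-c\psi}d\nu\le\Big(\int e^{-cR\psi}d\nu\Big)^{1/R}\le(Ce^R)^{1/R}\le C .$$

Solve the equation with $f$ proportional to $1+\nu(E)^{-1/2}1_E$. The function $F_1=\psi+\rho/R-1$ is psh on $X$ and satisfies $-C\le F_1\le0$ on $\overline E$. On $E$,
$$(dd^cF_1)^n\ge cR^{-n-k}\nu(E)^{-1/2}\mu .$$
The comparison principle [BT] gives $F\ge F_0+C_BR^\alpha\nu(E)^{1/2n}F_1$ on $E$. ∎

## 3. The approximating metrics

A *solution* with parameter $\varepsilon\in[0,1]$ is a smooth exhaustion function $\varphi$ on an open set $U\subset X$ such that $\omega=dd^c\varphi$ is a complete Kähler metric on each component of $U$ and
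$$\omega^n=e^{\varepsilon\varphi}\mu .$$
Its Ricci form is $-2\pi\varepsilon\omega$. We set $\varphi=+\infty$ outside $U$.

**Lemma 3.1.** *For every solution, $A_\varphi\le C(t+\varepsilon t^2)$, where $t=\varphi-\min\varphi$.*

*Proof.* The Riemannian Laplacian of $\varphi$ is a dimensional constant $2c_n$. Fix a point $q$ with $t=t(q)>0$. On $U\times\mathbb R_s$, the function $\varphi-\min\varphi+c_n(t-s^2)$ is harmonic. It is positive on the ball of radius $\sqrt t$ about $(q,0)$. The Cheng–Yau gradient estimate [CY1] gives $|\nabla\varphi|(q)\le C(t^{-1/2}+\varepsilon^{1/2})\,t$. ∎

**Lemma 3.2.** *Let $\varphi_j$ be solutions with parameters $\varepsilon_j\to\varepsilon$, and let $U\subset X$ be open. Assume the following.*

- *The $\varphi_j$ are uniformly bounded below.*
- *On each compact subset of $U$, they are uniformly bounded above for large $j$.*
- *For each $h$, the sets $\{\varphi_j\le h\}$ lie in a fixed compact subset of $U$ for large $j$.*

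*Then a subsequence converges in $C^\infty_{loc}(U)$ to a solution on $U$.*

*Proof.* Embed the affine variety $X$ in a complex Euclidean space. Suppose $\varphi_j(q)\le h$. By Lemma 3.1, a geodesic ball about $q$ of radius independent of $j$ lies in $\{\varphi_j\le h+1\}$. The Euclidean coordinates are harmonic and uniformly bounded on this ball. By [CY1] their gradients at $q$ are bounded, so $dd^c\varphi_j\ge c_h\,\omega_{\rm Eucl}$ at $q$.

The equation then gives the opposite bound. The Evans–Krylov and Schauder estimates give smooth subsequential convergence. The limit $\varphi$ exhausts $U$ and satisfies the inequality of Lemma 3.1. Hence $\log(1+\varphi-\min\varphi)$ is proper and has bounded gradient, so $dd^c\varphi$ is complete. ∎

**Definition.** A solution is *normalized* if $\min\varphi=0$. It is *centered* if $\overline\varphi$ attains its minimum over $\mathbb R^k_+$ on the ray $\mathbb R_+\xi$.

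For $h>0$, put $R=h^{1/\alpha}$ and let $\Delta$ be the closed convex hull of $\operatorname{Log}\{\varphi<h\}$. For $B\ge1$, a normalized solution is *$B$-tame at height $h$* if
$$\varepsilon h\le1,\qquad\Delta\subset\{|x|\le BR\},\qquad\varphi\le Bh\ \text{ wherever }\operatorname{dist}(\operatorname{Log},\Delta)\le R/B .$$
Such a solution is $B/\eta$-tame at every height in $[\eta h,h]$, for $0<\eta\le 1$.

**Proposition 3.3.** *There are $B_1,c_1>0$ with the following property. For arbitrarily large $H$ there is a normalized centered solution with parameter $1/H$ which is $B_1$-tame at height $H$ and whose domain contains $\{\rho\le c_1H^{1/\alpha}\}$.*

*Proof.* **The domains.** The $p_i$ are linearly independent, so
$$\Psi(x)=\frac1{2k}\sum_ie^{p_i(x)}$$
has positive definite Hessian. For $b\in\mathbb R^k_+$ let $P_b=\{x\in\mathbb R^k_+:\Psi(x-b)\le2\}$.

For $x\in P_b$, the vector $y=x-b$ satisfies $y_i\le\delta\sum y_j+C$. Hence $\sum y_j\le C$, and $y_i\le C$ for all $i$. In particular $P_b$ is bounded. If some $b_i=0$, then $y_i\ge0$, so also $\sum y_j\ge-C$. Thus for $b\in\partial\mathbb R^k_+$ the set $P_b$ lies within a distance $C_0$ of $b$, with $C_0$ independent of $b$.

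Fix a simplex $\Sigma=\{b\in\mathbb R^k_+:|b|=\text{const}\}$ so large that its relative boundary has distance greater than $C_0$ from the line $\mathbb R\xi$. For $b\in\Sigma$ and large $R$ put
$$\Psi_b=\Psi(\operatorname{Log}/R-b),\qquad U_b=\{\Psi_b<1\}\Subset X .$$
On $\{\Psi_b\le2\}$ we have $dd^c\Psi_b\ge c\beta_R/R$.

**Existence and a lower bound.** Let $s$ be a regular value of $\Psi_b$ close to $1$. By the Cheng–Yau theorem [CY2, vC], the strictly pseudoconvex set $\{\Psi_b<s\}$ carries a complete metric $dd^c\psi$ with
$$(dd^c\psi)^n=R^{-n-k}e^\psi\mu,\tag{3.1}$$
and $\psi\to\infty$ at the boundary. Thus $\psi-(n+k)\log R$ is a solution with parameter $1$.

For $s<s'\le2$, the function $\psi+n\log(s'-\Psi_b)$ attains its minimum. At a minimum point, $dd^c\psi\ge c\beta_R/(R(s'-\Psi_b))$. By (2.2) and (3.1), the minimum is at least $-C$. Letting $s'\downarrow s$ gives
$$\psi\ge-n\log(s-\Psi_b)-C.\tag{3.2}$$

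For fixed $R$, comparison with $-(n+1)\log(1-|z|^2)+\text{const}$ on coordinate balls gives local upper bounds. So Lemma 3.2 applies as $s\to1$. It produces a complete solution $\psi_b$ of (3.1) on $U_b$ that satisfies (3.2) with $s=1$. This solution is unique by Yau's Schwarz lemma [Yau]. Lemma 3.2 then shows that $\psi_b$ depends continuously on $b$ in $C^\infty_{loc}$.

**An upper bound.** We claim that for $\eta>0$ and $R\ge R_0(\eta)$,
$$\psi_b\le C_\eta\quad\text{on }\{\Psi_b\le1-\eta\}.\tag{3.3}$$
Let $q$ lie in this set. Take $r=c\eta R$, so that $\operatorname{Log}^{-1}(\operatorname{Log}q+[0,4r]^k)\subset U_b$. Let $\chi=\chi_0((\operatorname{Log}-\operatorname{Log}q)/r)$, where $\chi_0$ is a fixed cutoff supported in $(0,4)^k$ and equal to $1$ near $[\delta/4,3]^k$. Put $f=\psi_b+C\ge0$.

The arithmetic–geometric mean inequality and (2.2) give
$$dd^cf\wedge\beta_R^{n-1}\ge cR^{-k-1}e^{f/n}\mu\ge cR^{-k-1}f^2\mu .$$
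Multiply by $\chi^4$, integrate by parts, and use the last inequality of (2.2). This gives $\int\chi^4f^2d\mu\le C_\eta\int\chi^2f\,d\mu$. By Cauchy–Schwarz, $\int\chi^2f\,d\mu\le C_\eta R^k$. Lemma 2.1 now proves (3.3).

**Centering.** Let $C_*$ be the bound in (3.3) for $\eta=\frac14$. Since $\Psi(0)=\frac12$, we have $\overline{\psi_b}(Rb)\le C_*$. Using (3.2), fix a small $\eta$ such that $\psi_b>C_*+1$ wherever $\Psi_b\ge1-2\eta$.

For large $R$, the minimum of $\overline{\psi_b}$ can then be attained only in the compact convex set $\{x\in\mathbb R^k_+:\Psi(x/R-b)\le1-\eta\}$. There $\overline{\psi_b}$ is smooth and strictly convex. So it has a unique minimum point $Ry(b)$, and $y(b)$ is continuous in $b$.

On $\partial\Sigma$ we have $|y(b)-b|\le C_0$. Hence $b\mapsto y(b)$ and $b\mapsto b$ are homotopic as maps $\partial\Sigma\to(\mathbb R^k/\mathbb R\xi)\setminus\{0\}$. The second map extends to an affine isomorphism of $\Sigma$ onto a simplex with $0$ in its interior. By degree theory, $y(b)\in\mathbb R_+\xi$ for some $b\in\Sigma$. (For $k=1$ this is automatic.) Fix such a $b$.

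Since $p_i(\xi)>0$, we have $\Psi(-b)\le\Psi(y(b)-b)\le1-\eta$. Therefore $U_b\supset\{\rho\le cR\}$.

Finally put
$$H=R^\alpha e^{-(\min\psi_b)/n}\asymp R^\alpha,\qquad\varphi=H(\psi_b-\min\psi_b).$$
This is a normalized centered solution with parameter $1/H$. We have $\{\varphi<H\}\subset\{\Psi_b\le1-2\eta\}$, so tameness follows from (3.3) and the convexity of $\Psi$. ∎

## 4. Almost monotonicity

In this section $\varphi$ is $B$-tame at a large height $h=R^\alpha$, and constants may depend on $B$. Define
$$V(s)=\mu\{\varphi<s\},\qquad G=\Big\{x\in\mathbb R^k_+:\operatorname{dist}(Rx,\Delta)\le\frac R{2B}\Big\},$$
$$\tilde\varphi(x,\mathsf t)=\varphi(q(Rx,\mathsf t))/h,\qquad v(x)=\overline\varphi(Rx)/h .$$
The convex body $G$ is uniformly bounded and contains a cube of side $c$. On $G$ the function $v$ is smooth, $D^2v>0$, and $0\le v\le B$. Also $\tilde\varphi\ge1$ wherever $\operatorname{dist}(Rx,\Delta)\ge R/(4B)$.

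**Lemma 4.1.** $\displaystyle\int_G\int_{\mathcal T}|\tilde\varphi-v|^2\,d\mathsf t\,dx\le C/R.$

*Proof.* Let $\chi$ be a cutoff function of $\operatorname{Log}/R$ with bounded $C^2$ norm. Choose it equal to $1$ where $\operatorname{dist}(\operatorname{Log},\Delta)\le 3R/(4B)$, and supported where this distance is at most $R/B$. Since $d\varphi\wedge d^c\varphi\le\frac12dd^c\varphi^2$, integration by parts and (2.2) give
$$\int\chi\,d\varphi\wedge d^c\varphi\wedge\beta_R^{n-1}\le Ch^2/R .$$
By (2.1), the Dirichlet integral of $\varphi$ over $\{\chi=1\}$, in the flat coordinates $(w,z')$ of each chart, is at most $Ch^2R^{k-1}$.

Cover $RG$ by unit lattice cubes $Q$. Those within a fixed distance of $\partial\mathbb R^k_+$ contribute $O(h^2R^{k-1})$ to $\iint|\varphi\circ q-\overline\varphi|^2$.

For any other $Q$, consider in each chart the box $\{x\in Q',\ |z'|<1\}$, where $Q'$ is a concentric cube of fixed large size. If two charts overlap along $Y$ inside their unit balls, their boxes overlap in a set of measure at least $c$. Since $Y$ is connected, the Poincaré inequalities on these boxes give a single constant $c_Q$ such that $\int|\varphi-c_Q|^2\le C\int|\nabla\varphi|^2$, with both integrals summed over the boxes. The variance of $\varphi\circ q(x,\cdot)$ is at most its mean square distance from $c_Q$. Sum over $Q$ and rescale. ∎

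**Proposition 4.2.** *Let $\gamma=1/(10n\alpha)$ and $0<\eta<1$. If $\varphi$ is $B$-tame at height $h\ge h_0(B,\eta)$, then $V(h)\ge c_Bh^N$ and*
$$\frac{V(h')}{h'^N}\ge\big(1-C_{B,\eta}h^{-\gamma}\big)\frac{V(h)}{h^N}\qquad\text{for }\eta h\le h'\le h .$$

*Proof.* **Step 1: reduction to $v$.** Put
$$K_s=\{x\in G:v\le s\},\qquad W(s)=|K_s|,\qquad s_0=\min_Gv,\qquad\kappa=R^{-1/4}.$$
Lemma 4.1, Chebyshev's inequality and (2.4) give
$$W(s-\kappa)-C\kappa\le R^{-k}V(sh)\le W(s+\kappa)+C\kappa\qquad(s\le1).\tag{4.1}$$
Apply Lemma 2.2 to $F=\varphi$ and the constant $F_0=(\min(s_0,1)-2\kappa)h$. Since $\min\varphi=0$, we obtain
$$s_0\le CR^{-1/(8n)}.\tag{4.2}$$

By the Brunn–Minkowski inequality, $W^{1/k}$ is concave on $[s_0,\infty)$. It is strictly increasing on $[s_0,1]$. Contracting $G$ towards the minimum point of $v$, and using this concavity, we get
$$W(s)\ge cs^k,\qquad W'(s)\le2kW(s)/s\qquad(2s_0\le s\le1).\tag{4.3}$$
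Taking right derivatives, $g=W/W'$ is positive and nondecreasing on $(s_0,1)$.

**Step 2: a refined Brunn–Minkowski inequality.** With respect to surface measure on $\{v=s\}\cap\operatorname{int}G$, put
$$a(s)=\int\frac{A_v}{|\nabla v|},\qquad a^*(s)=\int\frac1{A_v|\nabla v|}.$$
The coarea formula and Cauchy–Schwarz give $aa^*\ge W'^2$ almost everywhere. We claim that for almost every $s\in(s_0,1)$,
$$g'\ \ge\ \frac1k+\frac{Wa^*}{W'^2}\ \ge\ \frac1k+\frac Wa .\tag{4.4}$$

Fix $s$ and let $t\downarrow0$. The error terms in this step may depend on $v$ and $s$. Suppose that $x+y\in K_{s+t}$, that $x-y\in K_{s-t}$, and that $v(x)\ge s-O(t^2)$. Strong convexity gives $|y|=O(t)$. Then $v(x-y)\le s-t$ gives $\nabla v(x)\cdot y\ge t-O(t^2)$. Therefore
$$v(x)\le s-\tfrac12D^2v(y,y)+O(t^3)\le s-\frac{t^2}{2A_v(x)}+O(t^3).$$
So $\frac12(K_{s+t}+K_{s-t})$ is contained in $K_s$ and misses a layer of volume at least $\frac12t^2a^*(s)-o(t^2)$. By Brunn–Minkowski,
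$$\Big(\frac{W(s+t)^{1/k}+W(s-t)^{1/k}}2\Big)^k\le W(s)-\frac{t^2}2a^*(s)+o(t^2).$$
Where $W$ is twice differentiable, this says $W''\le(1-\frac1k)W'^2/W-a^*$. Since $g'=1-WW''/W'^2$, we obtain (4.4).

**Step 3: the complex equation.** Let $F\ge0$ be Lipschitz and supported in $[0,1]$. Put
$$F_1(s)=\int_s^1F(t)\,dt,\qquad F_2(s)=\int_s^1F(t)e^{-\varepsilon ht}dt\le e^{-\varepsilon hs}F_1(s).$$
We have $A_\varphi\omega^n=n\,d\varphi\wedge d^c\varphi\wedge\omega^{n-1}$ and $\mu=e^{-\varepsilon\varphi}\omega^n$. Stokes' theorem gives
$$\int F(\varphi/h)\frac{A_\varphi}h\,d\mu=n\int F_2(\varphi/h)\,\omega^n\le n\int F_1(\varphi/h)\,d\mu .$$
By Lemma 3.1, $A_\varphi/h\le C$ on $\{\varphi\le Bh\}$. So (2.4), Lemma 4.1 and (2.5) yield
$$\int_GF(v)A_v\,dx\le n\int_GF_1(v)\,dx+C\operatorname{Lip}(F)R^{-1/2}.$$
Equivalently, $\int Fa\,ds\le n\int FW\,ds+C\operatorname{Lip}(F)R^{-1/2}$.

Put $\sigma=R^{-1/(10n)}=h^{-\gamma}$. By (4.2), $\sigma\ge4s_0$ for large $h$. Given $\sigma\le s_1<s_2\le1-\sigma$, take $F=\chi/W$. Here $\chi$ is the piecewise linear cutoff equal to $1$ on $[s_1,s_2]$ and supported within $\sigma/2$ of this interval. By (4.3), $\operatorname{Lip}(F)\le C\sigma^{-k-1}$. Since $R^{-1/2}\le\sigma^{k+2}$,
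$$\int_{s_1}^{s_2}\frac aW\,ds\le n(s_2-s_1)+C\sigma .\tag{4.5}$$

**Step 4: integration.** Use $W/a\ge2/n-a/(n^2W)$ in (4.4), integrate from $\sigma$ to $s$, and apply (4.5). We obtain
$$g(s)\ge\Big(\frac1k+\frac1n\Big)s-C\sigma=\frac sN-C\sigma\qquad(\sigma\le s\le1-\sigma).$$
Hence $(\log W)'\le N/s+C_\eta\sigma$ on $[\eta,1-\sigma]$. On $[\eta/2,\infty)$ the function $W$ is uniformly Lipschitz and bounded below by a positive constant. The proposition follows from (4.1) and (4.3). ∎

## 5. A lower density bound implies roundness

The constant $\Lambda$ in the next proposition does not depend on $B$. This is what allows the iteration in §6.

**Proposition 5.1.** *For every $\theta>0$ there is $\Lambda=\Lambda(\theta)\ge1$ with the following property. Let $\varphi$ be centered and $B$-tame at a height $h=R^\alpha\ge h_0(B,\theta)$. Assume that $V(h)\ge\theta h^N$ and that the domain of $\varphi$ contains $\{\rho\le\theta R\}$. Then*
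$$\{\varphi<h/2\}\subset\{\rho\le\Lambda R\},\qquad\varphi\le\Lambda h\ \text{ on }\{\rho\le R/\Lambda\}.\tag{5.1}$$

*Proof.* Consider any sequence of such solutions with $B$ fixed and $h\to\infty$. It suffices to prove (5.1) along a subsequence, with $\Lambda$ depending only on $\theta$. In this proof, constants depend on $B$ or $\theta$ only where indicated.

Write $G_j,v_j$ for the objects of §4, and omit the index elsewhere. Along a subsequence, $G_j\to G$ and $v_j\to v$ locally uniformly on $\operatorname{int}G$. Put
$$K=\{x\in\operatorname{int}G:v<1\},\qquad l=\min_i\,\sup_Kx_i .$$
By (4.2) and (4.3), $\inf v=0$. So $K$ is a nonempty bounded open convex set, and $\{v=1\}$ has measure zero. Every point of the open orthant at distance less than $1/(4B)$ from $K$ lies in $\operatorname{int}G$.

By Lemma 4.1 and (2.4), $\varphi/h-v(\operatorname{Log}/R)\to0$ in $L^1(R^{-k}\mu)$ over compact subsets of $\operatorname{int}G$. For the same reasons,
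$$(\operatorname{Log}/R)_*\big(R^{-k}\mu|_{\{\varphi<h\}}\big)\to dx|_K .\tag{5.2}$$
In particular $|K|\ge\theta$.

**Step 1: $\partial_\xi v\ge0$.** Let $\Theta=\omega_0^{m-1}\wedge\tau_1\wedge\dots\wedge\tau_k$. Define $P\ge0$ by $\omega\wedge\Theta=P\mu$. For a function $\chi$ of $\operatorname{Log}$, the identities $d\tau_i=-dx_i\wedge\omega_i$ and $d^c\tau_i=-d^cx_i\wedge\omega_i$ give
$$dd^c(\chi\Theta)=-\sum_i(\partial_i\chi)\,\omega_i\wedge\Theta+\chi\,dd^c\Theta .$$
Each term of $dd^c\Theta$ contains only $k-1$ of the forms $\partial x_i$ and only $k-1$ of their conjugates. Hence $|dd^c\Theta|\le Ce^{-\min x_i}\mu$. Integrating by parts and using (2.3), we obtain for $\chi\in C_c^\infty(\operatorname{int}G)$
$$\frac{R^{1-k}}h\int\chi(\operatorname{Log}/R)\,P\,d\mu\to-\int v\,\partial_\xi\chi\,dx .\tag{5.3}$$
Thus $\partial_\xi v\ge0$. A point of $K$ moved in the direction $-\xi$ therefore stays in $K$ until it reaches $\partial\mathbb R^k_+$.

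We draw two consequences. First, by convexity $K$ contains a point with all coordinates at least $l/(2k)$. So $K$ contains a segment parallel to $\xi$ of length at least $cl$.

Second, the solutions are centered, so the minimum points of $v_j$ subconverge to some $y\in\mathbb R_+\xi$. For $x\in K$ and $0<\lambda<1$, convexity and (4.2) give $v((1-\lambda)y+\lambda x)\le\lambda$. Moving in the direction $-\xi$, we find
$$\lambda K\subset K\quad\text{and}\quad v\le\lambda\ \text{ on }\lambda K.\tag{5.4}$$

**Step 2: $|K|^2l^m\le C$.** Near $Y$, the tangent space is the direct sum of the span of the $\partial_{w_i}$ and the $m$-plane $\bigcap\ker\partial x_i$. The function $P$ is comparable to the $\omega_0$-trace of $\omega$ on this plane. The determinant of a positive Hermitian matrix is at most the product of the determinants of its diagonal blocks. Since $\omega^n\ge\mu$, it follows that
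$$\big(\det(\varphi_{w_i\bar w_j})\,P^m\big)^{1/n}\ge c .\tag{5.5}$$

Let $\mathcal E$ be the open John ellipsoid of $K$. Transport two fixed nonnegative bump functions from the unit ball to $\mathcal E$ by an affine map, and divide them by $|\mathcal E|$. Choose them so that the resulting functions $\chi,\chi_1$ satisfy $\int\chi=1$, and $\chi_1\ge\sup\chi$ near $\operatorname{supp}\chi$.

The left side of (5.5) is a concave function of the pair $((\varphi_{w_i\bar w_j}),P)$. Average it over the points $q(Rx,\mathsf t)$ with respect to $\chi(x)\,dx\,d\mathsf t$. The mean of the matrix is $hR^{-2}\int v_jD^2\chi$. The mean of $P$ is at most $CR^{-k}\int\chi_1(\operatorname{Log}/R)P\,d\mu$. Since $h^n=R^{2k+m}$, Jensen's inequality and (5.3) give
$$\det\Big(\int v\,D^2\chi\Big)\cdot\Big|\int v\,\partial_\xi\chi_1\Big|^m\ge c .$$
Since $0\le v\le1$ on $\mathcal E$, the determinant is at most $C|K|^{-2}$. By Step 1, $\mathcal E$ has a chord parallel to $\xi$ of length at least $cl$. So the last integral is $O(1/l)$. This proves Step 2.

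**Step 3: a Morrey estimate at the vertex.** Let $\hat v$ equal $\min(v,\frac12)$ on $K$, and $\frac12$ on the rest of the orthant. We claim that
$$t^{1-k}\int_{[0,t]^k}|\nabla\hat v|^2\le C|K|\,l^{n-1}\qquad(0<t\le2l).\tag{5.6}$$

Relabel the components so that $l=\sup_Kx_1$. Put $r=tR$ and
$$\psi=x_1+\delta r\sum_ie^{-x_i/r}.$$
Then $0<\psi\le x_1+r$. Because $\omega_1\ge2\delta\omega_0$,
$$dd^c\psi\ge\delta\omega_0+\frac\delta r\sum_ie^{-x_i/r}\tau_i .$$
So $\psi$ is psh on $X$, and $dd^c\psi\ge c(\omega_0+r^{-1}\sum\tau_i)$ where all $x_i\le2r$.

Let $F=\min(\varphi/h,\frac12)$ and $\zeta=(1-\varphi/h)_+$. Lemma 3.1 gives
$$dF\wedge d^cF\le C\zeta^{2n}\omega/h,\qquad dd^c\zeta^s\le C\zeta^{s-2}\omega/h\quad(4\le s\le2n).$$
We integrate by parts repeatedly, in the manner of Błocki [Bl]. For $0\le i\le n-1$ put
$$I_i=\int\zeta^{2n-2i}\,\psi^i\,(\omega/h)^{i+1}\wedge(dd^c\psi)^{n-1-i}.$$
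Since $\psi^idd^c\psi\le dd^c\psi^{i+1}$, we have $I_i\le CI_{i+1}$ for $i\le n-2$. Together with (2.1), this gives
$$r^{1-k}\int_{[0,r]^k}|\nabla\overline F|^2dx\le C\int dF\wedge d^cF\wedge(dd^c\psi)^{n-1}\le CI_0\le Ch^{-n}\int_{\varphi<h}\psi^{n-1}d\mu .$$
Multiply by $R$ and let $h\to\infty$. By (5.2), the right side has upper limit at most $C\int_K(x_1+t)^{n-1}dx$. The functions $\overline F(Rx)$ converge to $\hat v$ in $L^1([0,t]^k)$. Lower semicontinuity of the Dirichlet integral proves (5.6).

**Step 4: the shape of $K$.** Let $e(t)=\langle\hat v\rangle_{[0,t]^k}$. By (5.6) and the Poincaré inequality,
$$\big\langle|\hat v-e(t)|^2\big\rangle_{[0,t]^k}\le Ct|K|l^{n-1}.$$
For $\lambda=t/\sup_K|x|$, the set $\lambda K$ occupies a fraction of $[0,t]^k$ that is independent of $t$. So (5.4) shows that $e(t)\to0$ as $t\to0$. Summing over dyadic cubes now gives
$$e(t)\le C\big(t|K|l^{n-1}\big)^{1/2}\qquad(0<t\le2l).\tag{5.7}$$

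Since $\hat v=\frac12$ where $x_1>l$, we have $e(2l)\ge\frac14$. Hence $|K|l^n\ge c$. Combine this with Step 2, with $|K|\ge\theta$, and with $0<m<2n$. We get
$$c\le l\le C\theta^{-2/m},\qquad|K|\le C .$$
So (5.7) becomes $e(t)\le C_\theta\sqrt t$.

Suppose a point of $[\delta t/32,t/2]^k$ lies outside the convex set $\{\hat v<\frac12\}$. Then so does half of the ball of radius $\delta t/32$ about it, and $e(t)\ge c$. Therefore, for a sufficiently small $t_0=t_0(\theta)\le\theta/k$,
$$[\delta t_0/32,\ t_0/2]^k\subset\{\hat v<\tfrac12\}\subset K .\tag{5.8}$$
As $K$ is convex and $|K|\le C$, it follows that $K\subset\{|x|\le\Lambda_1\}$ for some $\Lambda_1=\Lambda_1(\theta)\ge1$.

**Step 5: pointwise bounds.** Apply Lemma 2.1 with $r=t_0R/8$ and $s=0$ at any point with $\rho\le r$. The region required by the lemma lies in $\{\rho\le\theta R\}$, and $Q/R$ lies in the cube of (5.8). So $\varphi\le Ch$ on $\{\rho\le t_0R/8\}$.

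For the other inclusion, consider on $\{\varphi<h\}$ the psh functions
$$F=\varphi+64Bh\Big(\frac\varphi h-\frac12\Big)_+^3,\qquad F_0=h\Big(\frac\rho{\Lambda_1R}-1\Big).$$
By Lemma 3.1, $(dd^cF)^n\le C_B\mu$. By tameness $F_0<Bh$, so
$$\{F<F_0\}\subset\{\varphi<3h/4,\ \rho>\Lambda_1R\}.$$
This set has measure $o(R^k)$ by (5.2). Lemma 2.2 gives $F\ge F_0-o(h)$. On $\{\varphi<h/2\}$ we have $F=\varphi$, so $\rho\le2\Lambda_1R$ there when $h$ is large. ∎

## 6. Proof of Theorem A for $k<n$

### The iteration

Take the solutions of Proposition 3.3. By Proposition 4.2 there is $\theta\in(0,c_1]$, independent of $H$, with $V(H)\ge2\theta H^N$. Let $\Lambda=\Lambda(\theta)$. Choose $\eta\le\frac12$ and $B$ with
$$\Lambda(2\eta)^{1/\alpha}\le\frac1{2\Lambda},\qquad B=\max(B_1,2\Lambda/\eta).$$
Put $h_j=\eta^jH$ and $R_j=h_j^{1/\alpha}$.

Fix a large $h_*$, independent of $H$, with three properties. Proposition 4.2 with the constants $B,\eta$ applies at heights at least $h_*$. Proposition 5.1 with the constants $B/\eta,\theta$ applies at heights at least $\eta h_*$. Finally,
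$$\sum_{h_j\ge h_*}C_{B,\eta}h_j^{-\gamma}\le\frac12 ,$$
which can be arranged because the series is geometric.

We claim that, as long as $h_j\ge h_*$, the solution is $B$-tame at height $h_j$ and
$$\frac{V(h_j)}{h_j^N}\ge2\theta\prod_{i<j}\big(1-C_{B,\eta}h_i^{-\gamma}\big).$$
This holds for $j=0$. Assume it for $j$. Proposition 4.2 gives the volume inequality for $j+1$. It also gives $V(h)\ge\theta h^N$ for all $h\in[h_{j+1},h_j]$. So (5.1) holds at all these heights. Using (5.1) at $2h_{j+1}$ and at $h_j$, we find
$$\{\varphi<h_{j+1}\}\subset\{\rho\le2^{1/\alpha}\Lambda R_{j+1}\}\subset\Big\{\rho\le\frac{R_j}{2\Lambda}\Big\},\qquad\varphi\le\Lambda h_j\ \text{ on }\Big\{\rho\le\frac{R_j}\Lambda\Big\}.$$
Hence $\varphi$ is $B$-tame at height $h_{j+1}$, and the claim follows.

Thus (5.1) holds for all $h\in[h_*,H]$, with $\Lambda$ and $h_*$ independent of $H$. Let $H\to\infty$ and apply Lemma 3.2 with $U=X$. We obtain a complete Kähler metric $dd^c\varphi$ on $X$ with volume form $\mu$. The inequalities (5.1) give
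$$C^{-1}\rho^\alpha-C\le\varphi\le C(1+\rho^\alpha).$$

### Volume growth

Normalize $\min\varphi=0$ and fix $o\in X$. By Lemma 3.1, $\sqrt{1+\varphi}$ is Lipschitz. So $B(o,r)\subset\{\rho\le Cr^{2/\alpha}\}$ for $r\ge1$, and $\mu(B(o,r))\le Cr^{2N}$.

For the lower bound we average lengths of paths, in the spirit of [LT]. Let $e\in\mathbb R^k_+$ be a unit vector, and put $u(s)=\overline\varphi(se)$. The mean over $\mathsf t$ of the squared speed of $s\mapsto q(se,\mathsf t)$ is a constant multiple of $u''(s)$. Since $u$ is convex and $0\le u\le C(1+s)^\alpha$, we have $\int_S^{2S}u''\le CS^{\alpha-1}$ for $S\ge1$.

By Cauchy–Schwarz, the mean length of these paths over $[S,2S]$ is at most $CS^{\alpha/2}$. Summing over dyadic intervals gives
$$\overline{\operatorname{dist}(o,\cdot)}(x)\le C(1+|x|)^{\alpha/2}.\tag{6.1}$$
Markov's inequality now gives $\mu(B(o,CR^{\alpha/2}))\ge cR^k$. Hence $\mu(B(o,r))\asymp r^{2N}$. ∎

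## 7. Proof of Theorem B

Normalize $\min\varphi=0$. Then $\varphi$ is $B$-tame at all large heights, for a fixed $B$. Along a subsequence, $v_R(x)=R^{-\alpha}\overline\varphi(Rx)$ converges on the open orthant to a convex function $v\asymp|x|^\alpha$. Since the orthant is a polyhedron, $v$ extends continuously to its boundary. Lemma 4.1 and (2.4), applied at fixed multiples of the height $R^\alpha$, give the asserted $L^1$ convergence.

**Homogeneity.** Iterating Proposition 4.2 shows that $V(h)/h^N$ has a limit $\theta_\infty>0$. Hence $|\{v\le s\}|=\theta_\infty s^N$.

Use the notation of §4 for $v_R$, and fix $0<s_1<s_2<1$. By concavity of $W^{1/k}$, we have $g\to s/N$ uniformly on $[s_1,s_2]$. The coarea formula and (4.4) give
$$\int_{s_1<v_R<s_2}\frac{(A_{v_R}-ng(v_R))^2}{A_{v_R}W(v_R)}\,dx\le\int_{s_1}^{s_2}\Big(\frac aW-2n+n^2\Big(g'-\frac1k\Big)\Big)ds .$$
By (4.5), the upper limit of the right side is at most $(n-2n+n)(s_2-s_1)=0$. So $A_{v_R}\to nv/N$ in measure on $\{v<1\}$.

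Pass to the limit in $D^2v_R\ge\nabla v_R\otimes\nabla v_R/A_{v_R}$, using Fatou's lemma. We get $D^2v\ge\frac Nn\nabla v\otimes\nabla v/v$ on $\{v<1\}$. By rescaling, this holds on the whole open orthant. Since $1-N/n=1/\alpha$, the function $v^{1/\alpha}$ is convex.

It follows that $\lambda\{v\le s\}\subset\{v\le\lambda^\alpha s\}$ for $0<\lambda<1$. These two convex bodies have the same volume, so they are equal. Thus $v$ is homogeneous of degree $\alpha$.

**Uniform convergence.** Suppose $D_i\equiv d_iL$. After changing $\operatorname{Log}$ by a bounded amount, we may assume $\omega_i=d_i\omega_L$. Then $\xi$ is proportional to $\mathbf d$, and $\partial_{\mathbf d}v\ge0$ by (5.3). So $\ell(\operatorname{Log}/R)$ is psh for every affine function $\ell$ that supports $v$ at an interior point.

For $\eta>0$, the set $\{R^{-\alpha}\varphi<\ell(\operatorname{Log}/R)-\eta\}$ lies in $\{\rho\le C_\ell R\}$ and has measure $o(R^k)$. Apply Lemma 2.2, and approximate $v$ by finite maxima of such functions $\ell$. This gives $R^{-\alpha}\varphi\ge v(\operatorname{Log}/R)-o(1)$ on $\{\rho\le BR\}$.

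For the opposite inequality, apply Lemma 2.1 to $R^{-\alpha}\varphi$ with $r=\eta R$ and $s=\max_{Q/R}v$. Let $R\to\infty$, and then let $\eta\to0$.

**The equation.** Let $u$ be smooth near $\mathbb R^k_+$, with $D^2u>0$ and $\partial_{\mathbf d}u\ge0$ on $\mathbb R^k_+$. Then
$$dd^cu(\operatorname{Log}/R)=R^{-1}(\partial_{\mathbf d}u)\,\omega_L+R^{-2}\sum u_{ij}\,dx_i\wedge d^cx_j\ge0 .$$
Expand $R^n$ times the $n$-th power of this form. A term containing $\partial x_I\wedge\bar\partial x_J$ has mass $O(R^{|I\cap J|-|J|})$ on $\{\rho\le BR\}$. So only the terms with $I=J$ survive in the limit. By (2.3), the pushforward under $\operatorname{Log}/R$ converges to
$$\mathcal M(u)=\sum_J\frac{n!}{(n-|J|)!}\,(L^{n-|J|}\cdot D_J)\,(\partial_{\mathbf d}u)^{n-|J|}\det(u_{ij})_{i,j\in J}\,dx_J .$$

On the relative interior of the face $\mathbb R^J_+$ we have $\partial u(x)=\nabla u(x)-\sum_{i\notin J}\mathbb R_+e_i$. Integrating $(p\cdot\mathbf d)_+^m$ over these cones shows that
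$$\mathcal M(u)(E)=\frac{n!}{m!}(L^m\cdot Y)\int_{\partial u(E)}(p\cdot\mathbf d)_+^m\,dp .\tag{7.1}$$

The corresponding limit measure for $R^{-\alpha}\varphi$ is $dx$. Let $\chi\in C_c^\infty(\mathbb R^k)$. Factor the difference of the two $n$-th powers and integrate by parts repeatedly, as in the Chern–Levine–Nirenberg inequality. By (2.2) and the cutoff bound following it,
$$\Big|\int\chi\,d\mathcal M(u)-\int_{\mathbb R^k_+}\chi\,dx\Big|\le C\sup_{\operatorname{supp}\chi\,\cap\,\mathbb R^k_+}|u-v| ,$$
where $C$ depends on $\chi$ and on local bounds for $u$ and $v$.

Take $u$ to be a mollification of $v(\cdot+\eta\mathbf d)$ plus $\eta\sum x_i^2$, and let $\eta\to0$. The Legendre transforms converge, so their gradients converge almost everywhere. Hence the measures (7.1) converge weakly to the one defined by $\partial v$. That measure therefore equals $dx$. ∎

## 8. Nonexistence for $k=n$

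Suppose that $k=n$ and that $\varphi$ satisfies (2) of Theorem A, with $\min\varphi=0$. We derive a contradiction.

**Coordinates.** If $M=\mathbb P^n$, pass to the double cover branched along the quadric component of $D$. This cover is étale over $X$. So we may assume that $M\subset\mathbb P^{n+1}$ is a quadric and $D_i=\{z_i=0\}$.

By the normal crossing condition, the line $z_1=\dots=z_n=0$ meets $M$ transversally. Completing the square, we get $M=\{y_1y_2=Q(z_1,\dots,z_n)\}$. Each $z_i^2$ occurs in $Q$, because the conic $\bigcap_{j\ne i}D_j$ is smooth. Setting $z_n=1$ and $f(z)=Q(z,1)$, we have, up to a constant factor in $\Omega$,
$$X=\{y_1y_2=f(z)\}\subset\mathbb C^2\times(\mathbb C^*)^{n-1},\qquad\Omega=\frac{dy_1}{y_1}\wedge\bigwedge_{i<n}\frac{dz_i}{z_i}.$$

**A vector field of asymptotically constant length.** Lemma 3.1, whose proof does not use $k<n$, gives $\rho\le C(1+\operatorname{dist}(o,\cdot))$. Hence $\mu(B(o,r))\le Cr^n$ for $r\ge1$. It also follows that the harmonic functions $\log|z_i|$ have at most linear growth. By [CY1] their gradients are bounded.

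Let $Z=y_1\partial_{y_1}-y_2\partial_{y_2}$. We have $\iota_Z\Omega=\bigwedge dz_i/z_i$, and $|\Omega|$ is constant. So $|Z|^2:=\partial\bar\partial\varphi(Z,\bar Z)$ is bounded. It is subharmonic by the Bochner formula. Put $\lambda=\sup|Z|^2>0$.

On a complete manifold with $\operatorname{Ric}\ge0$, the means of a bounded subharmonic function over $B(o,r)$ tend to its supremum [PL]. Thus
$$\int_{B(o,r)}(\lambda-|Z|^2)\,d\mu=o(r^n).\tag{8.1}$$

**Two torus charts.** For $i=1,2$, the set $\{y_i\ne0\}$ is a torus $(\mathbb C^*)^n$ with coordinates $(y_i,z)$, and $\mu$ is a Haar measure on it. Let $u_i(t,s)$ be the mean of $\varphi$ over $\{\log|y_i|^2=t,\ \log|z_j|^2=s_j\}$. Then $u_i$ is convex on $\mathbb R^n$ and $0\le u_i\le C(1+|t|+|s|)^2$. Moreover $\partial_t^2u_i$ is the corresponding mean of $|Z|^2$.

The proof of (6.1) shows that the mean distance from $o$ on these compact tori is at most $C(1+|t|+|s|)$. For each fixed $B$, Markov's inequality and (8.1) with $r=BR$ give
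$$0\le\int_{|t|+|s|\le R}(\lambda-\partial_t^2u_i)\le\frac{CR^n}B+o(R^n).$$
So along a subsequence, the functions $R^{-2}u_i(Rt,Rs)$ converge locally uniformly to convex functions of the form
$$\tfrac\lambda2t^2+a_i(s)\,t+b_i(s).$$
These are convex in $s$ for every real $t$. Letting $t\to\pm\infty$ shows that $a_1$ and $a_2$ are affine.

**Comparison of the charts.** Let $\Phi(t,z)$ be the mean of $\varphi$ over the circle $\log|y_1|^2=t$ in the fiber over $z$. Then $0\le\Phi_{tt}\le\lambda$. If $f(z)\neq0$, the mean over the circle $\log|y_2|^2=t$ is $\Phi(\log|f(z)|^2-t,z)$.

Put $g(s)=2\max(0,s_1,\dots,s_{n-1})$, and take $s$ for which this maximum is attained only once. Then one monomial dominates $f$ on the torus $\log|z_j|^2=Rs_j$. On this torus $\log|f|^2=Rg(s)+O(1)$ as $R\to\infty$. Therefore
$$\partial_tu_2(0,Rs)=-\partial_tu_1(Rg(s),Rs)+O(1).$$
Divide by $R$ and pass to the limit. The $t$-derivatives converge by convexity, so
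$$a_2(s)=-\lambda g(s)-a_1(s).$$
This holds for a dense set of $s$. Hence $g$ is affine, which is false for $n\ge2$. This completes the proof of Theorem A. ∎
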